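# Beyond the one-level density: on GRH, more than 94.5% of quadratic Dirichlet L-functions are non-zero at the central point

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Chowla conjectured that $L(\frac12,\chi_D)\ne0$ for every fundamental discriminant $D$. The best previous lower bounds for the proportion of non-vanishing are as follows.

- Soundararajan [So] obtained $7/8$ unconditionally.
- Özlük and Snyder [OS] obtained $15/16$ on the Generalized Riemann Hypothesis (GRH).
- Katz and Sarnak obtained $(19-\cot\frac14)/16=0.94273\ldots$ on GRH; see [ILS, Appendix A].

The last bound dates from the 1990s and is still quoted as the record in [KPS] and [Ah]. It is the exact optimum of the one-level density method with the known Fourier support $(-2,2)$. Higher-level densities are known in the corresponding range [Ga, ERR], but such statistics have given better bounds only for vanishing to high order; compare [HM]. Over $\mathbb F_q(T)$ with $q\equiv1\pmod 8$, density one was recently proved for imaginary characters by algebraic methods [KPS].

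We show that the Katz–Sarnak bound can be beaten without enlarging the support.

**Theorem 1.** *Assume GRH for $\zeta(s)$ and for quadratic Dirichlet $L$-functions. Let $\mathcal F(X)$ be the set of fundamental discriminants with $|D|\le X$. Then*
$$\limsup_{X\to\infty}\frac1{|\mathcal F(X)|}\sum_{D\in\mathcal F(X)}\operatorname{ord}_{s=1/2}L(s,\chi_D)\le\frac{19579}{179560}.$$
*Consequently $L(\frac12,\chi_D)\neq0$ for a set of fundamental discriminants of lower density at least*
$$\frac{339541}{359120}=0.94548\ldots$$
*The same holds for discriminants of either sign, and for the family $D=8d$.*

A proof of GRH for Dirichlet $L$-functions was announced by L. Alpöge in November 2026; see the account in [WG, §6.2]. I have not checked it, and I keep GRH as a hypothesis. If that proof is correct, Theorem 1 is unconditional. Chowla's conjecture and its density-one form are not proved here.

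**Method.** The classical argument bounds the order of vanishing by $\sum_\gamma h(\gamma\ell)^2$, where $\ell=\frac12\log X$ and $h$ is a fixed function with $h(0)=1$. We let the test function depend on $D$. Roughly, we take
$$G(\gamma\ell)=h(\gamma\ell)+Z_D'(\gamma)M_D(\gamma),$$
where $Z_D$ is Hardy's function and $M_D$ is a mollifier. The new term vanishes at $\gamma=0$, and it partly cancels $h$ at the other zeros. The idea of mollifying a derivative at the zeros is due to Conrey, Ghosh and Gonek [CGG].

The explicit formula turns $\sum_\gamma G(\gamma\ell)^2$ into a Dirichlet polynomial of length below $X^2$. We average it using the key idea of Bui, Florea and Keating [BFK], which builds on work of Conrey and Keating. In this range the mean consists of a diagonal (Type-0) term and the squares on the dual side of Poisson summation (Type-I). These match the zero-swap and one-swap terms of the ratios formula. Related computations over $\mathbb Q$ appear in [So] and [CR].

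Section 2 proves the form of this principle that we need. Section 3 constructs $G$. Sections 4 and 5 evaluate the resulting matrix integral exactly.

## 2. Type-0 and Type-I terms

Every fundamental discriminant is $D=\kappa d$, with $\kappa\in\{\pm1,\pm4,\pm8\}$ and $d$ positive, odd and squarefree. Fix $\kappa$ and a class of $d$ modulo $8$ for which $\kappa d$ is fundamental. Then $\eta=\chi_D(2)$ is constant. Fix a non-zero $\Phi\ge0$ in $C_c^\infty(0,\infty)$. Let $\mathbb E$ be the average over this class with weights $\Phi(d/X)$, and put $\ell=\frac12\log X$.

For $U\in USp(2N)$ write
$$C_U(x)=\det(1-xU)=\sum_n\lambda_nx^n,\qquad 1/C_U(x)=\sum_m\mu_mx^m.$$
For $W\in C_c^\infty(\mathbb R^{2J})$ define
$$\mathcal D_W(D)=\sum_{n_j,m_j\ge1}\ \prod_{j=1}^J\frac{\chi_D(n_jm_j)\mu(m_j)}{\sqrt{n_jm_j}}\;W\Big(\frac{\log\mathbf n}\ell,\frac{\log\mathbf m}\ell\Big),$$
$$\mathcal D_W(U)=\sum_{n_j,m_j\ge0}\ \prod_{j=1}^J\lambda_{n_j}\mu_{m_j}\;W\Big(\frac{\mathbf n}N,\frac{\mathbf m}N\Big).$$
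Call $W$ *admissible* if the sum of the $2J$ coordinates is less than $4$ on its support.

**Proposition 2.** *Assume GRH and let $W$ be admissible. Suppose $W_N\to W$ uniformly with all derivatives, the supports lying in a fixed compact set. Then the following limits exist and are equal:*
$$\lim_{X\to\infty}\mathbb E\,\mathcal D_W(D)=\lim_{N\to\infty}\int_{USp(2N)}\mathcal D_{W_N}(U)\,dU.$$

For the proof, choose a small $\delta>0$ such that the coordinate sum is at most $4-4\delta$ on the support of $W$. Put
$$\widehat W(\alpha,\beta)=\int W(\mathbf z,\mathbf y)e^{\alpha\cdot\mathbf z+\beta\cdot\mathbf y}\,d\mathbf z\,d\mathbf y.$$
If all the $\alpha_j,\beta_j$ have real part $\sigma+O(1)$ with $\sigma\ge0$, integration by parts gives
$$\widehat W(\alpha,\beta)\ll_A e^{(4-4\delta)\sigma}(1+|\alpha|+|\beta|)^{-A}.\tag{1}$$
Write $\int^*$ for $(2\pi i)^{-2J}$ times the integral over $\Re\alpha_j=j+1$, $\Re\beta_j=2$. Let $\alpha^{(j)}$ be $\alpha$ with the sign of $\alpha_j$ changed, and set
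$$Y(\alpha,\beta)=\frac{\prod_{j,l}(\alpha_j+\beta_l)}{\prod_{j\le l}(\alpha_j+\alpha_l)\prod_{j<l}(\beta_j+\beta_l)}.$$
The numerator and denominator each have $J^2$ linear factors. We show that both limits equal
$$\mathcal L(W)=\int^*\widehat W(\alpha,\beta)\Big(Y(\alpha,\beta)+\sum_je^{-2\alpha_j}Y(\alpha^{(j)},\beta)\Big).$$

### 2.1. The matrix side

Let $Y_N$ be $Y$ with each linear factor $s$ replaced by $N(1-e^{-s/N})$. The ratios theorem for $USp(2N)$ ([CFZ, §4], [BG]) states that, for $\Re\beta_j>0$ and $N\ge J$,
$$\int\prod_j\frac{C_U(e^{-\alpha_j/N})}{C_U(e^{-\beta_j/N})}\,dU=\sum_{\epsilon\in\{\pm1\}^J}e^{\sum_j(\epsilon_j-1)\alpha_j}\,Y_N(\epsilon_1\alpha_1,\dots,\epsilon_J\alpha_J,\beta).$$
Multiplying by $\widehat W_N$ and applying $\int^*$ gives $\int\mathcal D_{W_N}\,dU$. On these contours every factor $s$ in a denominator has $|\Re s|\ge1$. Dominated convergence therefore replaces $\widehat W_N,Y_N$ by $\widehat W,Y$ in the limit.

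If at least two $\epsilon_j$ equal $-1$, translate all the contours to the right by the same amount $\sigma$. No denominator vanishes. By (1) the term is $O(\sigma^{O(1)}e^{-4\delta\sigma})$ as $\sigma\to\infty$, so it is zero. The remaining terms give $\mathcal L(W)$.

### 2.2. A consequence of GRH

Put $Q=X^{1-\delta}$. Then $\mathcal D_W(D)=\sum_nA(n)\chi_D(n)n^{-1/2}$, where $A(n)\ll X^\varepsilon$ is supported on $n\le Q^2$. Moreover
$$A(n)=\int^*\widehat W(\alpha,\beta)\tau(n),\qquad\sum_n\frac{\tau(n)}{n^s}=R_1(s),\qquad R_\chi(s)=\prod_j\frac{L(s+\alpha_j/\ell,\chi)}{L(s+\beta_j/\ell,\chi)}.$$

On GRH, for non-principal $\chi$ of conductor $q$ and $\Re s\ge\frac12+\varepsilon$, we have $L(s,\chi)^{\pm1}\ll(q(2+|s|))^\varepsilon$. The same holds for $\zeta$ away from its pole [IK, Theorem 5.19].

**Lemma 3.** *Let $\chi$ be a non-principal primitive quadratic character of conductor $q$. Let $0\le\theta\le2$ and $\Re t_1,\Re t_2\le\theta$. Suppose $g$ is multiplicative, with*
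$$g(p^j)\ll p^{j\theta},\qquad g(p)=\chi(p)(p^{t_1}-p^{t_2})+O(p^{\theta-1}).$$
*Then*
$$\sum_n\frac{A(n)g(n)}{\sqrt n}\ll Q^{2\theta}\big(qX(2+|t_1|+|t_2|)\big)^\varepsilon.$$

*Proof.* The series $\sum\tau(n)g(n)n^{-1/2}$ equals $R_\chi(\frac12-t_1)/R_\chi(\frac12-t_2)$ times an Euler product. That product converges absolutely, and is uniformly bounded, when all $\Re\alpha_j,\Re\beta_j\ge(\theta+\varepsilon)\ell$. Start with contours far to the right and move them to these lines. Now use (1) and the bounds above. ∎

### 2.3. The dual sum

Write $n=2^\nu n'$ with $n'$ odd, and let $n_0$ be the product of the primes dividing $n'$ to an odd power. Detect the class of $d$ by the four real primitive characters $\xi$ of conductor $r\mid8$. Define
$$\Sigma_\xi=\sum_{d\text{ odd, squarefree}}\xi(d)\Phi\Big(\frac dX\Big)\sum_n\frac{A(n)}{\sqrt n}\,\eta^\nu\Big(\frac\kappa{n_0}\Big)\Big(\frac d{n'}\Big).$$
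Let $\widetilde\Phi$ be the Mellin transform of $\Phi$. Each class has total weight asymptotic to $X\widetilde\Phi(1)/\pi^2$, so it suffices to prove
$$\Sigma_\xi=\frac4{\pi^2}X\widetilde\Phi(1)\,\mathbf 1_{r=1}\,\mathcal L(W)+o(X).\tag{2}$$

Let $\zeta_m$ denote $\zeta$ with the Euler factors at $p\mid m$ removed. The character $\psi=\xi\cdot(\frac{\cdot}{n_0})$ is real and primitive modulo $rn_0$. Put
$$Z_n(s)=L(s,\psi)\prod_{p\mid2n}\big(1-\psi(p)p^{-s}\big)=\zeta_{2n}(2s)\sum_d\xi(d)\Big(\frac d{n'}\Big)d^{-s},\tag{3}$$
the second expression holding for $\Re s>1$. Mellin inversion gives
$$\Sigma_\xi=T_0+\frac1{2\pi i}\int_{(1/2+\varepsilon)}\widetilde\Phi(w)X^w\sum_n\frac{A(n)}{\sqrt n}\,\eta^\nu\Big(\frac\kappa{n_0}\Big)\frac{Z_n(w)}{\zeta_{2n}(2w)}\,dw.\tag{4}$$
Here $T_0$, the Type-0 term, is the residue at $w=1$. It comes from $r=n_0=1$.

We use Poisson summation in the form of the functional equation:
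$$L(1-v,\psi)=(rn_0)^{v-1/2}\big(\gamma_+(v)+\psi(-1)\gamma_-(v)\big)L(v,\psi),$$
$$\gamma_\pm(v)=(2\pi)^{-v}\Gamma(v)\big(\cos\tfrac{\pi v}2\pm\sin\tfrac{\pi v}2\big).$$
When $\psi(p)=\pm1$ we have
$$(1-p^{-2v})\frac{1-\psi(p)p^{v-1}}{1-\psi(p)p^{-v}}=1-\frac1p+\psi(p)p^{-v}(1-p^{2v-1}).$$
Expanding the Euler product therefore gives, for $\Re v>1$,
$$Z_n(1-v)=\sum_k\omega_k(v)\,n_0^{v-1/2}\Big(\frac k{n_0}\Big)\prod_{p\mid n'}e_p(v).\tag{5}$$
Here $k$ runs over squarefree integers of both signs, and
$$e_p(v)=\begin{cases}1-p^{-2v},&p\mid rn_0,\\1-p^{2v-1},&p\nmid rn_0,\ p\mid k,\\1-p^{-1},&p\nmid rn_0k,\end{cases}$$
$$\omega_k(v)=\xi(k)\,r^{v-1/2}\,e_2(v)\,\gamma_{\operatorname{sgn}k}(v)\,\zeta(2v)\,|k|^{-v}.$$
The factor $\omega_k$ does not depend on $n$. There is exactly one $k$ for which $\kappa k$ is a square; call it $k_1\in\{\pm1,\pm2\}$.

In (4) insert Cauchy's formula
$$Z_n(w)=\frac1{2\pi i}\Big(\int_{(2)}-\int_{(-1)}\Big)Z_n(s)\,Q^{s-w}e^{(s-w)^2}\frac{(s-1)(2s-1)}{(w-1)(2w-1)}\,\frac{ds}{s-w}.$$
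Expand the first integral by (3), and the second by (5) with $v=1-s$. The factor $(s-1)(2s-1)$ cancels every pole met below except $s=w$. The Gaussian and $\widetilde\Phi$ absorb all polynomial growth in $s$ and $w$.

For each $d$, the sum over $n$ has the form in Lemma 3, with $\theta=t_1=0$, $t_2=-2s$ and
$$g(n)=\eta^\nu\Big(\frac{\kappa d}{n'}\Big)\prod_{p\mid n'}\frac{1-p^{-2s}}{1-p^{-2w}}.$$
For each $k\ne k_1$ and $\frac12\le\Re v\le2$, it has that form with $\theta=\Re v-\frac12$, $t_1=v-\frac12$, $t_2=-v-\frac12$ and
$$g(n)=\eta^\nu n_0^{v-1/2}\Big(\frac{\kappa k}{n_0}\Big)\prod_{p\mid n'}\frac{e_p(v)}{1-p^{-2w}}.$$
There are five cases. We omit factors $(dX)^\varepsilon$ and $(|k|X)^\varepsilon$.

1. For $d>Q$, stay on $\Re s=2$. The contribution is $\ll X^{1/2}Q^{3/2}\sum_{d>Q}d^{-2}$.
2. For $d\le Q$, move to $\Re s=0$. The residue at $s=w$ integrates to a multiple of $\Phi(d/X)=0$. The new integrals contribute $\ll X^{1/2}Q^{-1/2}\cdot Q$. If $\kappa d$ is a square, which forces $d=1$, we use the trivial bound $Q$ for the sum over $n$.
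3. For $|k|>Q$, stay on $\Re s=-1$. The contribution is $\ll X^{1/2}Q^{-3/2}Q^3\sum_{|k|>Q}k^{-2}$.
4. For $|k|\le Q$ with $k\ne k_1$, move to $\Re s=\frac12$. The contribution is $\ll X^{1/2}\sum_{|k|\le Q}|k|^{-1/2}$.
5. For $k=k_1$, move to $\Re s=1$. There the sum over $n$ is $\ll\sum_{n\le Q^2}(nn_0)^{-1/2}\ll\ell^2$. So the new integral contributes $\ll X^{1/2}Q^{1/2}$.

Each bound is $O(X^{1/2+\varepsilon}Q^{1/2})=o(X)$. Only the residue at $s=w$ in case 5 remains. This is the Type-I term $T_1$. Writing $u=1-w$ and moving the line of integration, we obtain $\Sigma_\xi=T_0+T_1+o(X)$, where
$$T_0=\tfrac12\mathbf 1_{r=1}X\widetilde\Phi(1)B(0),\qquad T_1=\frac1{2\pi i}\int_{(1/\ell)}\widetilde\Phi(1-u)X^{1-u}\omega_{k_1}(u)B(u)\,du,$$
$$B(u)=\sum_n\frac{A(n)}{\sqrt n}\,\frac{\eta^\nu n_0^{u-1/2}}{\zeta_{2n}(2-2u)}\prod_{p\mid n'}e_p(u).$$

### 2.4. The main terms

Replace $A(n)$ by $\tau(n)$ in $B(u)$. The Euler factor at an odd prime is
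$$1-p^{2u-2}+\Big(1-\frac1p\Big)\sum_{j\ge2\text{ even}}\frac{\tau(p^j)}{p^{j/2}}+\frac{p^u-p^{-u}}{\sqrt p}\sum_{j\text{ odd}}\frac{\tau(p^j)}{p^{j/2}}.$$
Suppose the real parts of $u$, $\alpha_j/\ell$, $\beta_j/\ell$ lie in $[-\frac1{10},\frac1{10}]$. Then this factor is
$$1+\frac{\tau(p^2)}p+\frac{\tau(p)(p^u-p^{-u})}p+O(p^{-8/5}).$$
Let $Y_X$ be $Y$ with each linear factor $s$ replaced by $\ell/\zeta(1+s/\ell)$. Comparing Euler factors gives, for $0\le\Re u\le1/\ell$,
$$B(u)=\int^*\widehat W(\alpha,\beta)\,E\Big(u,\frac\alpha\ell,\frac\beta\ell\Big)\,Y_X(\alpha,\beta)\,\frac{R_1(1-u)}{R_1(1+u)},$$
where $E$ is holomorphic and bounded in the region just described. At $\alpha=\beta=0$ we have $\tau(n)=\mathbf 1_{n=1}$. Hence $E(0,0,0)=\prod_{p>2}(1-p^{-2})=8/\pi^2$.

In $T_1$, move $u$ to $\Re u=\frac1{20}$. On RH the only poles crossed are the simple poles $u_j=\alpha_j/\ell$, and the new integral is $O(X^{19/20+\varepsilon})$. The residues give
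$$X\int^*\widehat W(\alpha,\beta)\sum_j\widetilde\Phi(1-u_j)\,\frac{\omega_{k_1}(u_j)}{\zeta(1-2u_j)}\,E\Big(u_j,\frac\alpha\ell,\frac\beta\ell\Big)\,e^{-2\alpha_j}Y_X(\alpha^{(j)},\beta).$$
Since $\zeta(0)=-\frac12$ and $e_2(0)=\frac12\mathbf 1_{r=1}$, we have
$$\omega_{k_1}(u)/\zeta(1-2u)\to\tfrac12\mathbf 1_{r=1}\qquad(u\to0).$$

For bounded $\Re s$, the function $\ell/\zeta(1+s/\ell)$ tends to $s$ and is $O(1+|s|)$. Its reciprocal is $O(1+|s|)$ if also $|\Re s|\ge1$. Dominated convergence in $T_0$ and $T_1$ now gives (2). This proves Proposition 2. ∎

## 3. The test function

For functions of $x$ we use the convention $\phi(x)=\int\hat\phi(s)e^{isx}ds$. Choose two real, smooth functions, both even in $s$:

- $\hat H(s)$, compactly supported in $|s|<2$;
- $\hat K_t(s)$, compactly supported in the open triangle $0<t<1$, $|s|<1-t$.

Fix $\rho>0$ such that $|s|\le1-t-\rho$ on the support of $\hat K$. Fix a smooth real $f$ with $f(z)+f(2-z)=2$ and $f(z)=0$ for $z\ge1+\rho/4$. Define
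$$h(x)=H(x)+\int_0^1K_t(x)(1+t)\cos((1+t)x)\,dt,$$
$$V(x,z)=f(z)(1-z)\sin((1-z)x),\qquad P(x,y)=\int_0^\infty K_{y+t}(x)\sin(tx)\,dt.$$
Our test function is
$$G(x)=h(x)+\sum_n\frac{\chi_D(n)}{\sqrt n}V\Big(x,\frac{\log n}\ell\Big)\cdot\sum_m\frac{\mu(m)\chi_D(m)}{\sqrt m}P\Big(x,\frac{\log m}\ell\Big).\tag{6}$$

It is a real, even Schwartz function, and $G(0)=h(0)$. On GRH the non-trivial zeros are $\frac12+i\gamma$ with $\gamma$ real, so
$$h(0)^2\operatorname{ord}_{s=1/2}L(s,\chi_D)\le\sum_\gamma G(\gamma\ell)^2.\tag{7}$$

The frequencies of $V(\cdot,z)$ are $\pm(1-z)$. Those of $P(\cdot,y)$ have absolute value at most $1-y-\rho$. Hence
$$\hat G(s)=\hat h(s)+\mathcal D_{w_s}(D),$$
where $\hat h$ is supported in $(-2,2)$, and $w_s(z,y)$ is smooth in $(s,z,y)$ and supported in
$$|s|+z+y\le2-\rho/2.\tag{8}$$
Here and below, weights are made compactly supported by a fixed smooth cutoff at negative values of $z$ and $y$. This changes none of the sums.

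The explicit formula [IK, Theorem 5.12], Stirling's formula and $\log|D|=2\ell+O(1)$ give
$$\frac12\sum_\gamma G(\gamma\ell)^2=F(D)+O\Big(\frac1\ell\int(1+x^2)G(x)^2dx\Big),$$
$$F(D)=(\hat G*\hat G)(0)-\frac1\ell\sum_n\frac{\Lambda(n)\chi_D(n)}{\sqrt n}\,(\hat G*\hat G)\Big(\frac{\log n}\ell\Big).\tag{9}$$

Write $\Lambda=\log*\mu$. Then $F$ is a constant plus a finite sum of terms $\mathcal D_W$ with $J\le3$. By (8), every such $W$ is admissible. The same is true of
$$\int(1+x^2)G(x)^2dx=2\pi\big(\hat G*\hat G-(\hat G*\hat G)''\big)(0).$$
By Proposition 2 the error term therefore has mean $O(1/\ell)$. With (7), this gives
$$\frac{h(0)^2}2\limsup_{X\to\infty}\mathbb E\operatorname{ord}_{s=1/2}L(s,\chi_D)\le\lim_{X\to\infty}\mathbb EF.\tag{10}$$

## 4. The matrix integral

Define
$$S(x)=\int_0^1K_t(x)\sin((1+t)x)\,dt,\qquad T(x)=\int_0^1K_t(x)^2dt,$$
$$\Delta(x)=\int_0^1\sin^2(vx)\,dv\int_0^1v^2\cos^2(vx)\,dv-\Big(\int_0^1v\sin(vx)\cos(vx)\,dv\Big)^2.$$

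**Proposition 4.** *We have $\lim\mathbb EF=\mathcal Q_1+\mathcal Q_2$, where*
$$\mathcal Q_1=\frac2\pi\int_0^\infty\!\!\int_0^1\big(H(x)\sin vx+S(x)\,v\cos vx\big)^2dv\,dx,\qquad\mathcal Q_2=\frac2\pi\int_0^\infty T(x)\Delta(x)\,dx.$$

*Proof.* **Step 1: the matrix version of $G$.** Let $e^{\pm i\theta_1},\dots,e^{\pm i\theta_N}$ be the eigenvalues of $U$, with $\theta_l\in[0,\pi]$. Put
$$Z(\theta)=\prod_l(2\cos\theta-2\cos\theta_l)=\sum_{n=0}^{2N}\lambda_n\cos((N-n)\theta).$$
Since $\lambda_n=\lambda_{2N-n}$, we have exactly
$$-Z'(\theta)/N=\sum_n\lambda_nV(N\theta,n/N).$$
For $N<j<2N$ put
$$q_j(\theta)=\sum_{0\le m<j-N}\mu_m\sin((j-N-m)\theta).$$
For a Schwartz function $\phi$ write
$$\phi^\circ(\theta)=\sum_{n\in\mathbb Z}\phi(N(\theta+2\pi n))=\frac1N\sum_{n\in\mathbb Z}\hat\phi(n/N)e^{in\theta}.$$
Abbreviate $k_j=K_{j/N-1}^\circ$, and set
$$G_N(\theta)=H^\circ(\theta)+\frac1{N^2}\sum_jk_j(\theta)\big(j\cos j\theta-Z'(\theta)q_j(\theta)\big).$$

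This is the periodisation of (6), with $\lambda_n,\mu_m$ as coefficients. The integrals defining $h$ and $P$ have become Riemann sums of step $1/N$. The Fourier coefficients of $G_N^2$ are $N^{-1}c_N(n/N)$, where $c_N$ is the corresponding Riemann sum for $\hat G*\hat G$. Thus
$$\sum_{l=1}^NG_N(\theta_l)^2=c_N(0)+\frac1N\sum_{n\ge1}c_N(n/N)\operatorname{tr}U^n.$$
Logarithmic differentiation of $C_U$ gives $\operatorname{tr}U^n=-\sum_{n_1+m_1=n}n_1\lambda_{n_1}\mu_{m_1}$.

Compare this with (9) and $\Lambda=\log*\mu$. Each term $\mathcal D_W(D)$ in $F$ has become $\mathcal D_{W_N}(U)$, where $W_N\to W$ with all derivatives. The constant terms converge as well. Proposition 2 gives
$$\lim_{X\to\infty}\mathbb EF=\lim_{N\to\infty}\int\sum_lG_N(\theta_l)^2\,dU.\tag{11}$$

**Step 2: interpolation.** We have
$$Z(\theta)q_j(\theta)=\sum_{m<j-N}\ \sum_{n\le2N}\lambda_n\mu_m\sin((j-m-n)\theta).$$
All the frequencies $j-m-n$ exceed $-N$. Because $(\lambda_n)$ and $(\mu_m)$ are inverse sequences, the terms with frequency above $N$ sum to $\sin j\theta$. Therefore
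$$I_j(\theta)=\sin j\theta-Z(\theta)q_j(\theta)$$
lies in the span of $\sin\theta,\dots,\sin N\theta$. It agrees with $\sin j\theta$ at every $\theta_l$. Since $Z(\theta_l)=0$, the function
$$G_N^*(\theta)=H^\circ(\theta)+N^{-2}\sum_jk_j(\theta)I_j'(\theta)$$
agrees with $G_N$ at every $\theta_l$.

**Step 3: orthogonality.** The functions $\varphi_n=\sqrt{2/\pi}\sin n\theta$ are orthonormal on $[0,\pi]$. By Weyl's integration formula, the angles $\theta_l$ have joint density $\Omega^2$, where
$$\Omega=\varphi_1\wedge\dots\wedge\varphi_N=(N!)^{-1/2}\det(\varphi_n(\theta_l)).$$

For fixed $\theta$, let $\iota$ and $\iota'$ be the interior products with the functionals $\varphi\mapsto\varphi(\theta)$ and $\varphi\mapsto\varphi'(\theta)/N$. On an antisymmetric function of $N$ variables, $\iota$ sets the first variable equal to $\theta$ and multiplies by $\sqrt N$. By symmetry,
$$\int\sum_lG_N^*(\theta_l)^2\,dU=\int_0^\pi\big\|\iota\big(G_N^*(\theta)\Omega\big)\big\|^2d\theta.\tag{12}$$

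Write $I_j=\sum_{n\le N}R_{jn}\sin n\theta$. By Cramer's rule, $R_{jn}\Omega$ is $\Omega$ with $\varphi_n$ replaced by $\varphi_j$. Hence
$$G_N^*(\theta)\Omega=H^\circ\Omega+\frac{\sqrt{\pi/2}}N\sum_jk_j\,\varphi_j\wedge\iota'\Omega.$$
Put $S_N(\theta)=N^{-1}\sum_jk_j(\theta)\sin j\theta$. Then
$$\iota\big(G_N^*(\theta)\Omega\big)=(H^\circ\iota+S_N\iota')\Omega-\frac{\sqrt{\pi/2}}N\sum_jk_j\,\varphi_j\wedge\iota\iota'\Omega.$$

Since $j>N$, the first term and the individual summands are mutually orthogonal. Let
$$\mathbf s=(\sin n\theta)_{1\le n\le N},\qquad\mathbf c=\big(\tfrac nN\cos n\theta\big)_{1\le n\le N}.$$
The integrand in (12) is then
$$\frac2\pi\,|H^\circ\mathbf s+S_N\mathbf c|^2+\frac2\pi\cdot\frac{\sum_jk_j^2}{N^2}\,\big(|\mathbf s|^2|\mathbf c|^2-(\mathbf s\cdot\mathbf c)^2\big).$$

Substitute $\theta=x/N$. On $0\le x\le\pi N$, the functions $H^\circ$ and $k_j$ are uniformly $O((1+x)^{-2})$. The sums over $n$ and $j$ are Riemann sums. By dominated convergence, (12) tends to $\mathcal Q_1+\mathcal Q_2$. Now apply (11). ∎

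## 5. Proof of Theorem 1

Combining (10) with Proposition 4 gives, whenever $h(0)\ne0$,
$$\frac12\limsup_{X\to\infty}\mathbb E\operatorname{ord}_{s=1/2}L(s,\chi_D)\le\frac{\mathcal Q_1+\mathcal Q_2}{h(0)^2}.\tag{13}$$
By Plancherel's theorem and Cauchy–Schwarz, $\mathcal Q_1$, $\mathcal Q_2$ and $h(0)$ are continuous in the $L^2$ norms of $\hat H$ and $\hat K$. So (13) extends to real square-integrable data, even in $s$, on the same interval and triangle. We take
$$\hat H(s)=a+b|s|\quad(|s|<2),\qquad\hat K_t(s)=2c\quad(|s|<1-t).$$
Then
$$h(0)=4a+4b+\tfrac83c,\qquad S(x)=c\int_0^2s\sin(sx)\,ds,\qquad\hat T(s)=c^2(2-|s|)_+^2.$$

**The term $\mathcal Q_1$.** Let $E_v(s)=(a+b|s|+\frac12cvs)\mathbf 1_{|s|<2}$. Then
$$H(x)\sin vx+S(x)\,v\cos vx=\int E_v(s)\sin((s+v)x)\,ds.$$
Plancherel's theorem for the sine transform gives
$$\mathcal Q_1=\int_0^1\Big(\int E_v^2-(E_v*E_v)(-2v)\Big)dv.$$
For $0\le v\le1$, direct integration gives
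$$\int E_v^2=4a^2+8ab+\tfrac{16}3b^2+\tfrac43c^2v^2,$$
$$\begin{aligned}(E_v*E_v)(-2v)={}&a^2(4-2v)+ab(8-8v+4v^2)+b^2\big(\tfrac{16}3-8v+4v^3\big)\\&-ac(4v^2-2v^3)-\tfrac43bc\,v^4+c^2\big(-\tfrac43v^2+2v^3-\tfrac13v^5\big).\end{aligned}$$
Therefore
$$\mathcal Q_1=a^2+\tfrac83ab+3b^2+\tfrac56ac+\tfrac4{15}bc+\tfrac49c^2.$$

**The term $\mathcal Q_2$.** The double-angle formulas give
$$4\Delta(x)=\frac13+\int_0^1\Big(v^2-\frac13\Big)\cos(2vx)\,dv-\frac18\iint_{[-1,1]^2}(v_1-v_2)^2\cos(2(v_1+v_2)x)\,dv_1dv_2.$$
The double integral, with its factor $\frac18$, equals $\frac1{12}\int_0^2(2-v)^3\cos(2vx)\,dv$. For $v\ge0$ we also have
$$\frac2\pi\int_0^\infty T(x)\cos(2vx)\,dx=2\hat T(2v)=8c^2(1-v)_+^2.$$
Hence
$$\begin{aligned}\mathcal Q_2&=2c^2\Big(\frac13+\int_0^1(1-v)^2\Big(-1+v+\frac{v^2}2+\frac{v^3}{12}\Big)dv\Big)\\&=2c^2\Big(\frac1{12}+\frac1{60}+\frac1{720}\Big)=\frac{73}{360}c^2.\end{aligned}$$

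**Conclusion.** The right side of (13) is
$$\frac{a^2+\frac83ab+3b^2+\frac56ac+\frac4{15}bc+\frac{233}{360}c^2}{(4a+4b+\frac83c)^2}.$$
When $c=0$ the test function does not depend on $D$, and we recover the classical values. The choice $(a,b,c)=(1,0,0)$ gives Özlük and Snyder's $1/16$. The choice $(5,-1,0)$ gives $11/192=0.05729\ldots$, just above the Katz–Sarnak optimum of about $0.05727$.

Now take $(a,b,c)=(39,-5,16)$. The numerator is $78316/45$ and the denominator is $(536/3)^2$. The quotient is
$$\frac{19579}{359120}<0.05452.$$

The order of vanishing is non-negative. We may therefore let $\Phi$ approximate $\mathbf 1_{[1,2]}$ from above, sum over dyadic ranges, and sum over any collection of the classes $(\kappa,\ d\bmod8)$. This bounds the mean order of vanishing by $19579/179560$.

Every $L(s,\chi_D)$ has root number $+1$, so a central zero has order at least $2$. The discriminants with $L(\frac12,\chi_D)=0$ therefore have upper density at most $19579/359120$. ∎
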